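\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Au}{\mathcal{A}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\len}{\operatorname{len}}

\begin{document}
\title[A short proof of Arnold diffusion]{A short proof of Arnold diffusion in nearly
integrable systems with three degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new proof of Cheng's theorem that diffusion orbits exist for a cusp-residual set
of convex Hamiltonians
$$
H(x,y)=h(y)+\epsilon P(x,y),\qquad x\in\T^3,\ y\in\R^3 .
$$
The orbits lie on a prescribed energy level, join two given balls of the phase space, and
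visit given balls of the action space in any order. The proof works in $C^r$ for every
integer $r\ge2$, for general perturbations and for potentials. It uses no invariant
manifolds, no KAM iteration, and no regularity of barrier functions in the cohomology class.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By KAM theory, most orbits of a nearly integrable Hamiltonian system keep their action
variables almost constant for all time. With two degrees of freedom the invariant tori cut
the energy level into thin layers, and so all orbits do. With three or more, the tori leave
room for escape. Arnold \cite{Ar1} found an example where escape occurs, and he predicted
that it is the rule.

\smallskip
\noindent{\bf Conjecture} (\cite{Ar2}). {\it After a typical small perturbation of an
integrable system with at least three degrees of freedom, some orbit joins two given
neighborhoods of unperturbed tori lying on the same component of an energy level.}
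\smallskip

For {\it a priori} unstable systems, where a normally hyperbolic cylinder is given in
advance, diffusion was established in \cite{Be,CY1,CY2,DLS,Tr}. For convex {\it a priori}
stable systems with three degrees of freedom, it was announced by Mather \cite{Ma3} and
proved by Cheng \cite{C1}, see also \cite{C2,C3}. Kaloshin and Zhang \cite{KZ1} treated the
time-periodic version, and Marco \cite{Mar} developed a geometric approach. Cheng and Xue
\cite{CX} reached any number of degrees of freedom. A recent preprint of Gulkanov \cite{Gu}
treats analytic systems without convexity, for two neighborhoods and an unprescribed energy.

The proofs for smooth convex systems share one plan. Normal forms produce invariant
cylinders along a resonant path, and these are followed into the double resonances. The
cylinders are then used to control an uncountable family of homoclinic intersections well
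enough to make all of them generic at once. Each of these steps is long.

Here the cylinders are not needed. We show directly that a small random potential isolates
the minimal homoclinic orbits of all cohomology classes simultaneously. After that, the only
information required from perturbation theory is of a $C^0$ nature, and it follows by
compactness.

\subsection{Statement of the main result}
Let $\T^3=\R^3/\Z^3$ and
\begin{equation}\label{ham}
H(x,y)=h(y)+\epsilon P(x,y),\qquad (x,y)\in\T^3\times\R^3,
\end{equation}
where $h\in C^r$ has positive definite Hessian and $\min h=0$. Fix $E>0$ and a closed ball
$B\supset\{h\le E+1\}$. Let $\mathfrak F$ be either $C^r(\T^3\times B)$ or $C^r(\T^3)$, and
let $\mathfrak S_a$ be its sphere of radius $a$. A set is {\it cusp-residual} if it has the
form
$$
\mathfrak C_a=\{\lambda P:\ P\in\mathfrak R_a,\ \lambda\in R_P\},
$$
with $\mathfrak R_a$ residual in $\mathfrak S_a$ and $R_P$ residual in $[0,a_P]$,
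$0<a_P\le a$. We write $B_\delta(\cdot)$ for open balls.

\begin{theo}\label{main}
Let $r\ge2$ be an integer, $a,\delta>0$, $y_0,\dots,y_N\in h^{-1}(E)$ and
$x_0,x_N\in\T^3$. There is a cusp-residual set $\mathfrak C_a\subset\mathfrak F$ with the
following property. For each $\epsilon P\in\mathfrak C_a$ and each finite sequence of
indices $i_1,\dots,i_p$, some orbit in $H^{-1}(E)$ starts in $B_\delta(x_0,y_0)$, visits
$\T^3\times B_\delta(y_{i_1}),\dots,\T^3\times B_\delta(y_{i_p})$ in this order, and ends
in $B_\delta(x_N,y_N)$.
\end{theo}

For $r\ge8$ this is Theorem 1.1 of \cite{C1}, including its version for potentials.

\subsection{Brief review of weak KAM theory}
Let $H$ be a Tonelli Hamiltonian on $\T^n\times\R^n$: it is $C^2$, superlinear, and has
positive definite Hessian in $y$. Let $L$ be its Lagrangian. Unless stated otherwise, curves
and weak KAM solutions are taken on the covering
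$$
M=\R^n/2\Z^n .
$$
We use the following standard facts \cite{CI,Fa}.

\smallskip
({\bf W1}) A Lipschitz function $U$ on $\R^n$ has {\it class} $c$ if $U-c\cdot x$ is
$\Z^n$-periodic. The number $\alpha(c)$ is the least $e$ for which there is a
{\it subsolution} $H(x,dU)\le e$ (a.e.) of class $c$. It is also the least $e$ such that
$\int(L-c\cdot\dot\gamma+e)\,dt\ge0$ for all closed curves in $\T^n$. The function $\alpha$
is convex, superlinear, and monotone in $H$. If $e>\alpha(c)$, there is a smooth $U$ of
class $c$ with $H(x,dU)<e$.

({\bf W2}) Put $A_c(\gamma)=\int(L-c\cdot\dot\gamma+\alpha(c))\,dt$. Let $F_c(x,x')$ be the
infimum of $A_c$ over curves from $x$ to $x'$. Let $h_c^\infty(x,x')$ be the lower limit of
$A_c$ over curves whose ends tend to $x,x'$ and whose durations tend to infinity. Both
functions are Lipschitz and satisfy the triangle inequality. The Aubry set
$\Au(c)=\{x:h^\infty_c(x,x)=0\}$ is the lift of the Aubry set of $\T^n$, and
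$$
h_c^\infty(x,x')=\min_{a\in\Au(c)}\big(F_c(x,a)+F_c(a,x')\big).
$$
In particular $h^\infty_c=F_c$ if one argument is in $\Au(c)$. The relation
$F_c(a,a')+F_c(a',a)=0$ splits $\Au(c)$ into compact {\it Aubry classes}. A curve is
{\it semi-static} if each of its segments realizes $F_c$. It is then the projection of an
orbit of energy $\alpha(c)$, and as $t\to\pm\infty$ it accumulates only on $\Au(c)$. Each
Aubry class is a union of complete semi-static curves.

({\bf W3}) There is a $C^1$ function $U$ of class $c$ with $H(x,dU)\le\alpha(c)$, the
inequality being strict outside $\Au(c)$ \cite{FS}.

({\bf W4}) A {\it backward solution} is a viscosity solution of $H(x,c+du)=\alpha(c)$.
Examples are $h_c^\infty(z,\cdot)$ and minima of solutions, and $\Z^n$-periodic solutions
exist. Every backward solution satisfies $u(x')-u(x)\le F_c(x,x')$ and
\begin{equation}\label{repr}
u(x)=\min_{a\in\Au(c)}\big(u(a)+F_c(a,x)\big).
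\end{equation}
A curve is {\it calibrated} if the increment of $u$ along it equals $A_c$. Every point is
the end of a calibrated ray $(-\infty,0]\to M$. The momentum $y$ of a calibrated curve
satisfies $y-c\in D^+u$ at the final point, where $D^+$ is the superdifferential. At
interior points $u$ is differentiable and $y=c+du$. {\it Forward solutions}, such as
$h_c^\infty(\cdot,z)$, are the viscosity solutions of $H(x,c-dv)=\alpha(c)$. They have the
same properties with time reversed and $y=c-dv$. Solutions are semiconcave, locally
uniformly in $c$. The set $\arg\min(u+v)$ is a disjoint union of complete semi-static
curves, along which $u,v$ are differentiable and $y=c+du=c-dv$.

\smallskip
We also use three properties of semiconcave functions \cite{CS}. The set $D^+u(x)$ contains
a limit of gradients. If $u\ge u'$ with equality at $x$, then $D^+u(x)\subset D^+u'(x)$. If
$u_j\to u$ uniformly with a common semiconcavity constant and $x_j\to x$, then all limit
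points of $D^+u_j(x_j)$ lie in $D^+u(x)$.

\subsection{Outline of the proof}
Section 2 contains the main new point. For a random potential, a family of semi-static
curves that can be told apart by their positions is finite, whatever the class $c$. The
reason is that such curves give arbitrarily many near-coincidences of action, while only a
bounded number of parameters is available to arrange them. The closest earlier result is the
theorem of Bernard and Contreras \cite{BC}, which bounds the number of ergodic minimal
measures but does not see homoclinic orbits. The probability estimate is a variant of the
isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}.

Section 3 constructs orbits along a transition chain on the boundary of the convex body
$K=\{\alpha\le E\}$. It is an autonomous and abridged form of Bernard's forcing theory
\cite{Be}, which unifies the mechanisms of Arnold and Mather \cite{Ma2}. Sections in the
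autonomous case come from \cite{LC}, and the use of a finite covering goes back to Fathi,
see \cite{CP}. Because of Section 2, Arnold's mechanism is available in the interior of
every rational segment of $\partial K$.

Sections 4 and 5 produce such segments by passing to a homogenized Hamiltonian. The tool is
Evans' perturbed test function \cite{Ev}. A related limit of weak KAM solutions is studied
in \cite{KZ2}. To pass a strong double resonance we go around it at constant averaged
energy, which is Cheng's idea \cite{C1}.

In Section 6 the resonances are chosen after $P$ has been approximated by a trigonometric
polynomial. The homogenized systems are then explicit. A similar order of choices appears in
\cite{Gu}, and hierarchies of resonances are used in \cite{CX,KZ2}.

\section{Finiteness of semi-static curves}

In this section and the next, $H$ is any Tonelli Hamiltonian on $\T^n\times\R^n$.

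\begin{defi}
A family of complete $c$-semi-static curves is separated if each member contains a point $x$
such that $x+\Z^n$ meets the closures of only finitely many members. The Hamiltonian is
regular if, for every $c\in\R^n$, every separated family is finite.
\end{defi}

\begin{theo}\label{generic}
For every integer $r\ge2$ there are $V\in C^r(\T^n)$ of arbitrarily small norm such that
$H+V$ is regular.
\end{theo}

\subsection{A random potential}
We measure distances in the maximum norm. Fix a smooth $\phi:\R^n\to[0,1]$ equal to $1$ on
$\{|x|\le\frac12\}$ and supported in $\{|x|<1\}$. For $\rho=\frac14,\frac18,\dots$ and grid
points $q\in\rho\Z^n/\Z^n$, regard $\phi_{\rho,q}(x)=\phi((x-q)/\rho)$ as a function on
$\T^n$, and call it a {\it bump of scale} $\rho$. Given $\eta\in(0,1)$, put
$$
V=\eta\sum_{\rho,q}\rho^{r+1}\xi_{\rho,q}\,\phi_{\rho,q},
$$
where the $\xi_{\rho,q}$ are independent and uniform in $[0,1]$. Then
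$\|V\|_{C^r}=O(\eta)$. Write
$A_{c,e}(\gamma)=\int(L-V-c\cdot\dot\gamma+e)\,dt$.

\begin{lem}\label{isolation}
Fix $(c,e)\in\R^{n+1}$, $b\in\R$, $\theta,\tau>0$, a set $\Gamma$ of curves of bounded
duration and speed, and bumps $\phi_1,\dots,\phi_m$ of scale $\rho$. Let
$$
\Gamma_i=\Big\{\gamma\in\Gamma:\ \int\phi_i(\gamma)\,dt\ge\tau,\quad
\int\phi_{i'}(\gamma)\,dt=0\ \text{ for } i'<i\Big\}.
$$
Then the event
\begin{equation}\label{event}
\big|\inf_{\Gamma_i}A_{c,e}-b\big|\le\theta\qquad(i=1,\dots,m)
\end{equation}
has probability at most $\big(2\theta/(\eta\rho^{r+1}\tau)\big)^m$.
\end{lem}

\begin{proof}
We may assume that no $\Gamma_i$ is empty, so the bumps are distinct. Let $\xi_i$ be the
random variable attached to $\phi_i$, and freeze all the others. The $i$-th infimum does not
depend on $\xi_1,\dots,\xi_{i-1}$, and it decreases in $\xi_i$ at rate at least
$\eta\rho^{r+1}\tau$. So, given $\xi_{i+1},\dots,\xi_m$, the $i$-th inequality confines
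$\xi_i$ to an interval of length at most $2\theta/(\eta\rho^{r+1}\tau)$. Integrate
successively in $\xi_1,\dots,\xi_m$.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
We show that $H+V$ is almost surely regular. It suffices to treat classes $c$ in a fixed
ball. All objects below refer to $H+V$. The letter $C$ denotes constants independent of $c$,
of $\rho$ and of the random variables. Since $V$ is bounded, such constants bound
$|\alpha(c)|$, the speed of semi-static curves, $|F_c|$ and the Lipschitz constant of $F_c$.
We consider only curves obeying this speed bound. Put
$$
T=\rho^{-d},\qquad d=(n+2)(2n+r+1)+1 .
$$

\noindent{\bf Step 1.} {\it Almost surely, for all small $\rho$ and every $c$, there is a
set of at most $n+1$ grid points such that every $c$-semi-static segment of duration $T$
comes within $\rho$ of one of them modulo $\Z^n$.}

Suppose this fails for $\rho$ and $c$, and let $m=n+2$. Choose inductively semi-static
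segments $\gamma_1,\dots,\gamma_m$ of duration $T$ and grid points $q_1,\dots,q_m$ such that
$\gamma_i$ stays farther than $\rho$ from $q_1,\dots,q_{i-1}$ and
$\int\phi_{\rho,q_i}(\gamma_i)\,dt\ge\rho^nT$. The point $q_i$ exists because the
$\rho^{-n}$ bumps of scale $\rho$ have sum at least $1$.

Let $\Gamma$ be the set of curves of duration $T$. We have $A_c\ge-C$ on $\Gamma$ and
$A_c(\gamma_i)\le C$. Rounding $(c,\alpha(c))$ to $T^{-1}\Z^{n+1}$ changes the actions by at
most $C$. Hence (\ref{event}) holds for the rounded pair, with $b=0$, $\theta=C$ and
$\tau=\rho^nT$. Summing over the rounded pairs and the grid points, we bound the probability
of failure by
$$
C\,T^{n+1}\rho^{-nm}\big(\rho^{n+r+1}T\big)^{-m}=C\rho .
$$
The Borel--Cantelli lemma proves the claim.

\smallskip
\noindent{\bf Step 2.} Now let $m=(d+1)(n+1)+2n+2$ and $m'=4^n(n+1)^2m$. Suppose that the
conclusion of Step 1 holds and that some $c$ has an infinite separated family. Discarding
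finitely many members after each choice, we find members $\gamma_1,\dots,\gamma_{m'}$,
parametrized so that the closure of $\gamma_i$ misses $\gamma_{i'}(0)+\Z^n$ for $i'<i$. There
are then bumps $\phi_1,\dots,\phi_{m'}$ of one scale and a rational $\tau>0$ with
$$
\int_{-1}^1\phi_i(\gamma_i)\,dt\ge\tau,\qquad \phi_{i'}(\gamma_i)\equiv0\quad(i'<i).
$$
There are countably many choices of $(\phi_1,\dots,\phi_{m'},\tau)$. We fix one and show
that it occurs with probability zero.

Let $\rho$ be small. The points given by Step 1 have at most $2^n(n+1)$ lifts to $M$. Cut
each $\gamma_i$ at a time in $[-T-1,-1]$ and at a time in $[1,T+1]$ when it is within $\rho$
of one of these lifts. At least $m$ of the resulting segments go from near the same lift $q$
to near the same lift $q'$. Let $\Gamma$ be the set of curves of duration at most $2T+2$
from the closed $\rho$-ball at $q$ to the closed $\rho$-ball at $q'$. Then
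$A_c\ge F_c(q,q')-C\rho$ on $\Gamma$, whereas our $m$ segments satisfy
$A_c\le F_c(q,q')+C\rho$.

Round $(c,\alpha(c))$ to $\rho T^{-1}\Z^{n+1}$, and round $F_c(q,q')$ to $b\in\rho\Z$. Then
(\ref{event}) holds with $\theta=C\rho$ for $m$ of the fixed bumps. The number of choices of
the rounded pair, of $b,q,q'$ and of the $m$ bumps is $O(\rho^{-(d+1)(n+1)-1-2n})$. The scale
of the bumps and $\tau$ do not depend on $\rho$, so each of these events has probability
$O(\rho^m)$. Their union has probability $O(\rho)$. Therefore the probability that it occurs
for all small $\rho$ is zero. \qed

\begin{cor}\label{finite}
If $H$ is regular, every $\Au(c)$ has finitely many Aubry classes. Moreover, if $u$ is a
backward and $v$ a forward solution, only finitely many of the curves forming
$\arg\min(u+v)$ are not contained in $\Au(c)$.
\end{cor}

\begin{proof}
A set $x+\Z^n$ has $2^n$ points in $M$. Curves taken from different Aubry classes have
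disjoint closures, so they form a separated family. The curves of the second assertion are
disjoint, and their closures add only points of the $\Z^n$-invariant set $\Au(c)$. Marking a
point outside $\Au(c)$ on each shows that they too form a separated family.
\end{proof}

\section{Variational construction of connecting orbits}

Let $E>\min\alpha$ and $K=\{\alpha\le E\}$, so that $\partial K=\alpha^{-1}(E)$. Since
$\min_yH(x,y)\le\min\alpha$, the velocity $\partial_yH$ does not vanish on $H^{-1}(E)$.

\subsection{Transition chain}
A {\it section} is a compact hypersurface with boundary $O\subset M$ having a constant
normal vector $m$. A vector $\xi\in\R^n$ is {\it exact on} $O$ if $\xi=dg$ for a function
$g$ defined near $O$.

\begin{defi}
Let $c\in\partial K$ and let $w,v$ be semiconcave near a section $O$. We call $O$ a window
for $(w,v)$ if each minimum point $z$ of $(w+v)|_O$ lies outside $\partial O$ and
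$$
m\cdot\partial_yH(z,y)>0\qquad\text{for all } y\in\big(c+D^+w(z)\big)\cup\big(c-D^+v(z)\big).
$$
\end{defi}

Windows are {\it stable}: if $c_j\to c$, and $w_j\to w$, $v_j\to v$ uniformly with a common
semiconcavity constant, then $O$ is a window for $(w_j,v_j)$ and $c_j$ when $j$ is large.
This follows from the upper semicontinuity of minimum points and of superdifferentials.

\begin{defi}
A class $c\in\partial K$ is
\begin{itemize}
\item of type {\rm(A)} if $c\pm sk\in K$ for some $s>0$ and some primitive $k\in\Z^n$;
\item of type {\rm(M)} for a linear subspace $\Lambda$ if some section, on which all vectors
of $\Lambda$ are exact, is a window for every pair of a backward and a forward solution.
\end{itemize}
Let $\Pi$ be an affine subspace with direction $\Lambda$ which meets $\inte K$. A connected
subset of $\Pi\cap\partial K$ is a link if each of its points is of type {\rm(A)} or of type
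{\rm(M)} for $\Lambda$. A transition chain is a union of finitely many links, each meeting
the next.
\end{defi}

Let $X\subset M\times\R^n$ be a closed, forward invariant subset of $H^{-1}(E)$. For a given
class $c$, a semiconcave function $w$ is {\it carried} by $X$ if $(x,c+dw(x))\in X$ wherever
$w$ is differentiable. Let $R(X)$ be the set of $c\in\partial K$ which have a backward
solution carried by $X$. This set is closed. Indeed, normalized solutions have uniformly
convergent subsequences, the limit is a solution, and its gradients are limits of gradients.

\begin{theo}\label{connect}
If $H$ is regular, a transition chain which meets $R(X)$ is contained in $R(X)$.
\end{theo}

\subsection{Orbits through a window}
Assume from now on that $H$ is regular, and fix $c\in\partial K$. Let $O$ be a section or a
point, and let $w$ be semiconcave near $O$. Suppose that
\begin{equation}\label{coercive}
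\alpha(c-\xi)<E\quad\text{for some $\xi$ which is exact on $O$.}
\end{equation}
This is automatic for a point or a small disk. Consider the backward solution
$$
f(x)=\min_{z\in O}\big(w(z)+h_c^\infty(z,x)\big).
$$

\begin{lem}\label{orbit}
Let $f$ be differentiable at $x$ and put $v=h_c^\infty(\cdot,x)$. Then $(x,c+df(x))\in X$ in
each of the following cases:
\begin{enumerate}
\item $O=\{z\}$, and $X$ contains all $(z,y)\in H^{-1}(E)$ with $y$ near $c-D^+v(z)$;
\item $w$ is carried by $X$, and $O$ is a window for $(w,v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi=dg$ near $O$. For curves $\gamma:[0,T]\to M$ from $O$ to $x$, the number
$\nu(\gamma)=g(\gamma(0))+\int\xi\cdot\dot\gamma\,dt$ does not change under deformations.
With $\kappa=E-\alpha(c-\xi)>0$ we have
\begin{equation}\label{lower}
A_c(\gamma)=A_{c-\xi}(\gamma)+\kappa T-\int\xi\cdot\dot\gamma\,dt\ \ge\ \kappa T-\nu(\gamma)-C .
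\end{equation}
Take curves whose durations tend to infinity and for which
$w(\gamma(0))+A_c(\gamma)\to f(x)$. By (\ref{lower}), their invariants $\nu_j$ tend to
infinity. Minimize $w(\gamma(0))+A_c(\gamma)$ over all curves from $O$ to $x$ with
$\nu=\nu_j$. Along a minimizing sequence the duration is bounded above by (\ref{lower}), and
away from zero by superlinearity. So Tonelli's theorem gives a minimizer $\gamma_j$. Its
duration is free, hence it is an orbit of energy $E$, say from $(z_j,y_j)$ to $(x,y_j')$.
Its speed is bounded, so its duration tends to infinity with $\nu_j$. It follows that
$w(z_j)+A_c(\gamma_j)\to f(x)$.

Pass to a subsequence with $(z_j,y_j,y_j')\to(z,y,y')$. The first and last segments of
$\gamma_j$ of duration one converge to curves $\gamma,\gamma':[0,1]\to M$, and
$$
w(z)+A_c(\gamma)+v(\gamma(1))\le f(x),\qquad f(\gamma'(0))+A_c(\gamma')\le f(x).
$$
By the first inequality, $z$ minimizes $w+v$ on $O$ and $\gamma$ is calibrated by $v$, so
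$y\in c-D^+v(z)$. By the second, $\gamma'$ is calibrated by $f$, so $y'=c+df(x)$. As $X$ is
closed and forward invariant, it remains to show that $(z_j,y_j)\in X$ for large $j$.

In case (1) this is the hypothesis. In case (2), $z_j\notin\partial O$ for large $j$. Let
$p_j\in D^+w(z_j)$ be a limit of gradients, so that $(z_j,c+p_j)\in X$. Varying the initial
point of $\gamma_j$ within $O$ shows that $c+p_j-y_j$ is parallel to $m$. At both $c+p_j$ and
$y_j$, the convex function $H(z_j,\cdot)$ equals $E$ and has positive derivative in the
direction $m$. Therefore $y_j=c+p_j$.
\end{proof}

\subsection{Passing between Aubry classes}
Say that the Aubry class of $a\in\Au(c)$ is {\it reached} if $F_c(a,\cdot)$ is carried by $X$
on a neighborhood of this class.

For every backward solution $u$ and every $a\in\Au(c)$ there is $a'\in\Au(c)$ with
\begin{equation}\label{source}
u(a)=u(a')+F_c(a',a),\qquad u=u(a')+F_c(a',\cdot)\ \text{ near the class of }a'.
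\end{equation}
Indeed, the first equality defines a partial order $a'\preceq a$ on the finite set of Aubry
classes. Take a minimal class below that of $a$. On it, and hence near it, no other class
attains the minimum in (\ref{repr}).

\begin{lem}\label{reach}
Let $w$ be carried by $X$, let $a\in\Au(c)$, and let $O$ be a window for $(w,F_c(\cdot,a))$
satisfying $(\ref{coercive})$. Then there are a point $a'$ in a reached class and a minimum
point $z$ of $w+F_c(\cdot,a)$ on $O$ such that $F_c(z,a')+F_c(a',a)=F_c(z,a)$.
\end{lem}

\begin{proof}
Apply (\ref{source}) to $f$ and $a$. The two sides of the inequality
$$
w+F_c(\cdot,a')+F_c(a',a)\ \ge\ w+F_c(\cdot,a)
$$
have the same minimum $f(a)$ on $O$. So every minimum point $z$ of the left side minimizes
the right side, with equality at $z$, and $D^+F_c(\cdot,a')(z)\subset D^+F_c(\cdot,a)(z)$.
Thus $O$ is a window for $(w,F_c(\cdot,a'))$. By stability, it is a window for
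$(w,h_c^\infty(\cdot,x))$ for all $x$ near the class of $a'$. By Lemma \ref{orbit}, $f$ is
carried by $X$ near this class, where it equals $f(a')+F_c(a',\cdot)$.
\end{proof}

\begin{lem}\label{disk}
Let $a_0,a_1$ lie in different Aubry classes, $u=F_c(a_0,\cdot)$ and $v=F_c(\cdot,a_1)$.
Every neighborhood of either class contains a small disk $O$ which is a window for $(u,v)$.
The minimum point $z$ of $(u+v)|_O$ is unique, $z\notin\Au(c)$, and
$u(z)+v(z)=F_c(a_0,a_1)$.
\end{lem}

\begin{proof}
We have $\min(u+v)=F_c(a_0,a_1)$. The boundary of a small neighborhood of either class misses
$\Au(c)$. Curves from $a_0$ to $a_1$ whose actions tend to $F_c(a_0,a_1)$ cross this
boundary, so it contains a point $z\in\arg\min(u+v)$. By Corollary \ref{finite}, near $z$ the
set $\arg\min(u+v)$ lies in finitely many disjoint curves, and these accumulate only on
$\Au(c)$. Let $m$ be the velocity of the curve through $z$. A small disk centered at $z$ with
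normal $m$ meets $\arg\min(u+v)$ only at $z$, and it is a window by (W4).
\end{proof}

\begin{lem}\label{all}
The following are equivalent: {\rm(i)} $c\in R(X)$; {\rm(ii)} some Aubry class is reached;
{\rm(iii)} every backward solution is carried by $X$.
\end{lem}

\begin{proof}
Clearly (iii) implies (i), and (i) implies (ii) by (\ref{source}). Assume (ii), and suppose
that the class of $a_1$ is not reached. Order the classes by putting $a\le a'$ when
$F_c(a,a_1)=F_c(a,a')+F_c(a',a_1)$, and let $a_0$ lie in a maximal reached class. Take the
disk of Lemma \ref{disk} so near that class that $w=F_c(a_0,\cdot)$ is carried by $X$ around
it. Lemma \ref{reach} gives $a'$ in a reached class with
$$
F_c(a_0,z)+F_c(z,a')+F_c(a',a_1)=F_c(a_0,a_1).
$$
Hence $a_0\le a'$, and by maximality we may take $a'=a_0$. Then $F_c(a_0,z)+F_c(z,a_0)=0$,
which contradicts $z\notin\Au(c)$. So all classes are reached.

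Let a backward solution $u$ be differentiable at $x$. Let $\gamma$ be a calibrated ray ending
at $x$, and $a\in\Au(c)$ an accumulation point of $\gamma$. Then $u=u(a)+F_c(a,\cdot)$ on
$\gamma$, so $\gamma$ is calibrated by $F_c(a,\cdot)$. Its orbit therefore lies in $X$ at
times when $\gamma$ is near $a$. By forward invariance, $(x,c+du(x))\in X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connect}]
Let $Y\subset\Pi$ be a link. As $R(X)$ is closed, it suffices to show that $R(X)\cap Y$ is
open in $Y$. Suppose that $c_j\in Y\setminus R(X)$ converge to $c\in Y\cap R(X)$. Pick
$b_j\in\Au(c_j)$. Along a subsequence, $v_j=F_{c_j}(\cdot,b_j)$ converges to a forward
solution $v$ for $c$. We claim that there are a backward solution $u$ and a window $O$ for
$(u,v)$ on which all vectors parallel to $\Pi$ are exact.

For type (M) this holds by definition. For type (A), every closed curve in $\T^n$ satisfies
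$A_c(\gamma)\ge s|k\cdot[\gamma]|$, by (W1). Take $a\in\Au(c)$ and $g\in\Z^n$ with
$k\cdot g=1$. A curve in $M$ between $a$ and $a+g$ projects to a closed curve with
$k\cdot[\gamma]$ odd. So these points lie in different Aubry classes. By the time-reversed
form of (\ref{source}), there is $a_1\in\Au(c)$ such that $v-F_c(\cdot,a_1)$ is constant near
the class of $a_1$. Choose $a_0$ in another class. Lemma \ref{disk}, with the disk near the
class of $a_1$, proves the claim.

By Lemma \ref{all}, $u$ is carried by $X$. Near $O$ choose $g_j\to0$ with $dg_j=c-c_j$, and
put $w_j=u+g_j$. Since $c_j+dw_j=c+du$, the function $w_j$ is carried by $X$ for the class
$c_j$. For large $j$, $O$ is a window for $(w_j,v_j)$. Condition (\ref{coercive}) holds
because $\Pi$ meets $\inte K$. Lemmas \ref{reach} and \ref{all} give $c_j\in R(X)$, a
contradiction.
\end{proof}

\section{Homogenized Hamiltonian}

We return to (\ref{ham}), with $P$ in a bounded subset of $\mathfrak F$ and $\epsilon$ small.
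Composing $h$ with a convex increasing function which is the identity on $[0,E+\frac12]$, we
make $h$ superlinear. We replace $P$ by $\zeta(y)P(x,y)+(1-\zeta(y))P(x,y_0)$, where the
cutoff $\zeta$ equals $1$ on $\{h\le E+\frac12\}$ and is supported in $\inte B$. Now $H$ is
Tonelli and its flow on the level $E$ is unchanged. By monotonicity,
\begin{equation}\label{alpha}
|\alpha-h|\le C\epsilon .
\end{equation}
The next estimate is known \cite{BK,BKZ}.

\begin{lem}\label{sqrt}
For $c\in\partial K$, all backward and forward solutions are $C\sqrt\epsilon$-semiconcave and
$C\sqrt\epsilon$-Lipschitz.
\end{lem}

\begin{proof}
Let $\gamma$ be a calibrated ray of $u$ ending at $x$ with momentum $y$. For $|\xi|\le2$ and
$T=\epsilon^{-1/2}$, compare $\gamma$ with $\gamma(t)+(1+t/T)\xi$ on $[-T,0]$. For bounded
velocities, $L_{\dot x\dot x}=O(1)$ while $L_{x\dot x}$ and $L_{xx}$ are $O(\epsilon)$.
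Taylor's formula and the Euler--Lagrange equation give
$$
u(x+\xi)-u(x)\le(y-c)\cdot\xi+C\sqrt\epsilon\,|\xi|^2 .
$$
This is the semiconcavity. The left side vanishes when $\xi$ is $\pm2$ times a basis vector,
whence $|y-c|\le C\sqrt\epsilon$. Forward solutions are treated by reversing time.
\end{proof}

\subsection{The limit of a sequence}\label{limit}
Let $\epsilon_j\to0$, $P_j\to P$ and $H_j=h+\epsilon_jP_j$. Let $K_j$ be the corresponding
bodies and $c_j\in\partial K_j$. Passing to a subsequence, assume that
$c_j\to y_*\in h^{-1}(E)$ and that $l\cdot\nabla h(c_j)/\sqrt{\epsilon_j}$ converges in
$[-\infty,\infty]$ for each $l\in\Z^3$. Let $\Lambda$ be the real span of those $l$ for which
the limit is finite. It is orthogonal to $\nabla h(y_*)\ne0$, so $\dim\Lambda\le2$.

Let $z_j$ minimize $h$ on $c_j+\Lambda$, and write
$$
c_j=z_j+\sqrt{\epsilon_j}\,\bar c_j,\qquad h(z_j)=E-\epsilon_je_j,\qquad
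\Omega_j=\nabla h(z_j)/\sqrt{\epsilon_j}.
$$
By convexity, $|c_j-z_j|^2\le C\nabla h(c_j)\cdot(c_j-z_j)\le C\sqrt{\epsilon_j}|c_j-z_j|$. So
$\bar c_j\in\Lambda$ is bounded, and by (\ref{alpha}) so is $e_j$. We assume
$\bar c_j\to\bar c$ and $e_j\to e$. Note that $\Omega_j\perp\Lambda$, and
$|l\cdot\Omega_j|\to\infty$ for $l\in\Z^3\setminus\Lambda$.

A function is {\it slow} if it is invariant under translations by $\Lambda^\perp$. Let $[P]$
be the average of $P(\cdot,y_*)$ over these translations; it keeps the Fourier modes lying in
$\Lambda$. With $Q=\nabla^2h(y_*)$, put
$$
G(x,p)=\tfrac12Qp\cdot p+[P](x).
$$
For $p\in\Lambda$ this is a Tonelli Hamiltonian on the {\it slow torus}
$\R^3/(\Z^3+\Lambda^\perp)$. Let $\bar\alpha:\Lambda\to\R$ be its $\alpha$-function. Its
minimum is $\bar\alpha(0)=\max[P]$.

There are trigonometric polynomials $\chi_j$, tending to $0$ in $C^1$, such that
$\Omega_j\cdot d\chi_j+P(\cdot,y_*)\to[P]$ uniformly. If $P(\cdot,y_*)$ is a trigonometric
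polynomial, divide each mode $l\notin\Lambda$ by $-2\pi i\,l\cdot\Omega_j$. The general case
follows by uniform approximation and a diagonal choice. Taylor's formula now gives, uniformly
in $x$ and in bounded $p\in\R^3$,
\begin{equation}\label{expand}
H_j\big(x,z_j+\sqrt{\epsilon_j}(p+d\chi_j)\big)
=E+\epsilon_j\big(\Omega_j\cdot p+G(x,p)-e+o(1)\big).
\end{equation}
In particular, let $W$ be a slow $C^1$ function of class $\bar c+p$. Then
$W_j=c_j\cdot x+\sqrt{\epsilon_j}(W-\bar c\cdot x+\chi_j)$ has class
$c_j+\sqrt{\epsilon_j}\,p$, and
\begin{equation}\label{lift}
H_j(x,dW_j)=E+\epsilon_j\big(G(x,dW)-e+o(1)\big).
\end{equation}

\begin{lem}\label{average}
{\rm(1)} Let $u_j$ be backward solutions for $(H_j,c_j)$ with $u_j(0)=0$. A subsequence of
$w_j=u_j/\sqrt{\epsilon_j}$ converges uniformly to a slow viscosity solution of
$G(x,\bar c+dw)=e$. In particular $\bar\alpha(\bar c)=e$. The same holds for forward
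solutions, with $\bar c-dw$ in place of $\bar c+dw$.

{\rm(2)} If $p\in\Lambda$ and $\bar\alpha(\bar c+p)<e$, then
$c_j+\sqrt{\epsilon_j}\,p\in\inte K_j$ for large $j$.
\end{lem}

\begin{proof}
By Lemma \ref{sqrt}, a subsequence of $w_j$ converges to some $w$. By (\ref{expand}),
$\Omega_j\cdot dw_j$ is bounded in $L^\infty$. So the Fourier coefficients of $w_j$ outside
$\Lambda$ tend to zero, and $w$ is slow. Let $\varphi$ be a smooth slow function on $M$ such
that $w-\varphi$ attains its maximum only on $x+\Lambda^\perp$. Maximum points of
$w_j-\chi_j-\varphi$ approach this set. Test the equation of $u_j$ there, and use
(\ref{expand}) with $p=\bar c_j+d\varphi\in\Lambda$. In the limit,
$G(x,\bar c+d\varphi(x))\le e$. Minima and forward solutions are handled in the same way.
Part (2) follows from (\ref{lift}), applied to a smooth strict subsolution.
\end{proof}

\subsection{Persistence of flats}
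Let $k\in\Lambda\cap\Z^3$. Call a number $s\ne0$ {\it admissible for} $k$ if there is a slow
$C^1$ function $W$ of class $\bar c+sk$ such that
\begin{itemize}
\item $G(x,dW)\le e$ everywhere;
\item for every slow subsolution $U$ of $G\le e$ of class $\bar c$, the function $W-U$ takes
finitely many values modulo $s$ on the set $\{x:G(x,dW)=e\}$.
\end{itemize}
The next lemma turns a segment of $\{\bar\alpha=e\}$ into an exact segment of $K_j$. This is
the step usually obtained from the persistence of an invariant cylinder.

\begin{lem}\label{flat}
If $s$ is admissible for $k$, then $c_j+\frac12s\sqrt{\epsilon_j}\,k\in K_j$ along a
subsequence.
\end{lem}

\begin{proof}
Apply Lemma \ref{average} to $\Z^3$-periodic solutions $u_j$, and put $U_j=c_j\cdot x+u_j$,
$U=\bar c\cdot x+w$. Choose a smooth $\psi:\R\to\R$ with $0\le\psi'\le1$ and
$\psi(t+s)=\psi(t)+s/2$, such that $\psi'=0$ near the values of $W-U$ on $\{G(x,dW)=e\}$. The
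function
$$
U_j+\sqrt{\epsilon_j}\;\psi\big((W_j-U_j)/\sqrt{\epsilon_j}\big)
$$
has class $c_j+\frac12s\sqrt{\epsilon_j}\,k$, and its differential is
$(1-\psi')\,dU_j+\psi'\,dW_j$ almost everywhere. The argument of $\psi$ converges uniformly to
$W-U$. So for large $j$, the function $G(x,dW)-e$ is below a fixed negative number wherever
$\psi'\neq0$. There $H_j(x,dW_j)<E$, by (\ref{lift}). By convexity our function is a
subsolution of $H_j\le E$.
\end{proof}

\section{Channels and the path around double resonance}

We keep the setting of Subsection \ref{limit} and examine the three limits which will occur.
Let $k\in\Lambda$ be a primitive integer vector. Given $\rho\in(0,\frac12)$, let $\beta\ge0$
be a smooth function on $\R/\Z$ with integral $1$, positive exactly on $(-\rho,\rho)$. Let
$\eta>0$.

\subsection{Single and weak double resonance}

\begin{lem}\label{weak}
Suppose that $[P]=e_0-\eta\beta(k\cdot x)$ with $e_0$ constant, and that $\bar\alpha\ge e$ on
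the line $\bar c+\R k$. Then some $s$ is admissible for $k$.
\end{lem}

\begin{proof}
Let $p$ be the point of the line with $Qp\cdot k=0$. Then
$e\le\bar\alpha(p)\le\frac12Qp\cdot p+e_0$. Let $U$ be a slow subsolution of class $\bar c$,
and write $dU=p+q$. On the slab $\{\beta(k\cdot x)=0\}\subset\T^3$ we have
$$
Qp\cdot q+\tfrac12Qq\cdot q\ \le\ e-\tfrac12Qp\cdot p-e_0\ \le\ 0 .
$$
The first term is the derivative of the periodic function $U-\bar c\cdot x$ in the direction
$Qp$, which is tangent to the slab. So its integral over the slab vanishes. Hence $q=0$ on the
slab, and $e=\frac12Qp\cdot p+e_0$.

Put $W=p\cdot x+\sigma\int_0^{k\cdot x}\beta$. Then $W-U$ is constant on each lift of the
slab, and
$$
G(x,dW)=e+\tfrac12\sigma^2\beta^2\,Qk\cdot k-\eta\beta .
$$
For small $\sigma$ this is less than $e$ outside the slab. Choose such a $\sigma$ for which
the class $p+\sigma k$ of $W$ differs from $\bar c$.
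\end{proof}

\subsection{Strong double resonance above the critical energy}
The next proof uses classical arguments on the two-torus \cite{He,Ma1,Ba2}.

\begin{lem}\label{strong}
Suppose that $\dim\Lambda=2$, that $G$ is regular on the slow torus, that $e>\max[P]$, and
that $\bar\alpha\ge e$ on $\bar c+\R k$. Then some $s$ is admissible for $k$.
\end{lem}

\begin{proof}
Identify the slow torus with $\T^2$. Give it the Jacobi metric, whose dual unit ball at $x$ is
$\{p:G(x,p)\le e\}$. The body $\bar K=\{\bar\alpha\le e\}$ consists of those $p$ for which
$p\cdot[\gamma]\le\len\gamma$ for all loops. It is thus the dual ball of the stable norm. Let
$g$ be the primitive homology class with $k\cdot g=0$ and $\bar c\cdot g>0$. Since the line
supports $\bar K$, the stable norm of $g$ is $\bar c\cdot g$.

Call $k\cdot[\gamma]$ the {\it degree} of a loop. Fix a subsolution of class $\bar c$, and let
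the {\it cost} $J(\gamma)\ge0$ of a curve be its length minus the increment of this
subsolution. For loops, $J=\len\gamma-\bar c\cdot[\gamma]$.

A loop of degree zero lifts to the cylinder $\R^2/\Z g$. After approximation by a polygon in
general position, it splits into simple loops, whose classes are $0$ or $\pm g$. It follows
that the least length in the class $\nu g$ is $\nu$ times the least length in the class $g$.
So the shortest loops of class $g$ have cost zero. Call them {\it minimal}. Parametrized with
energy $e$, they are calibrated by every solution, hence simple, disjoint and semi-static. By
regularity there are finitely many.

In the above splitting, the pieces of class $0$ or $-g$ have total length at most $J$. If $J$
is small, each piece of class $g$ is close to a minimal loop, by the Arzel\`a--Ascoli theorem.
The union of the pieces is connected. Therefore:

\smallskip
$(*)$ {\it a loop of degree zero and small cost is short, or it lifts into a small
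neighborhood of a single lift of a minimal loop.}
\smallskip

Let $s_\pm$ be the infimum of $J$ over loops of degree $\pm1$, and fix a minimal loop
$\gamma_0$. Each lift of $\gamma_0$ separates the cylinder. Cut a loop of degree $\pm q$,
$q\ge1$, at its first meetings with successive lifts of $\gamma_0$, and close the pieces along
$\gamma_0$ at no cost. This shows that $J\ge qs_\pm$. Hence $\bar c+sk\in\bar K$ for
$-s_-\le s\le s_+$. A loop of degree $1$ and a loop of degree $-1$, joined along $\gamma_0$,
form a loop of degree zero touching two lifts of $\gamma_0$. So $s_++s_->0$, by $(*)$.

Choose $s\ne0$ in $(-s_-,s_+)$. Then $\bar\alpha(\bar c+sk)=e$. A point of the Aubry set of
$\bar c+sk$ lies on loops of arbitrarily large duration $T$ and arbitrarily small action. The
action is at least $J-s\,k\cdot[\gamma]$, so these loops have degree zero and small cost. They
are not short, since a contractible loop has action at least $(e-\max[P])T$. By $(*)$, the
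Aubry set lies in the union of the minimal loops.

Let $W$ be given by (W3) for the class $\bar c+sk$. Along a minimal loop, both $W$ and any
subsolution $U$ of class $\bar c$ increase at unit rate in arc length. Thus $W-U$ is constant
on each lift of it, and $s$ is admissible.
\end{proof}

\subsection{Strong double resonance at the critical energy}
Here a bump in the potential keeps the minimal curves away from the boundary of a section, as
in Bangert's examples \cite{Ba1}.

\begin{lem}\label{bottom}
Let $\Lambda$ be spanned by independent primitive vectors $k,l$, and let
\begin{equation}\label{model}
[P]=Z(l\cdot x)-\eta\,\beta(k\cdot x)\,\beta(l\cdot x-t).
\end{equation}
Suppose that $Z$ is a nonconstant trigonometric polynomial, that $e\le\max Z$, and that
\begin{equation}\label{rho}
Z<\max Z\ \text{ on }[t-\rho,t+\rho],\qquad
\rho\Big(1+\frac{|Ql\cdot k|}{Ql\cdot l}\Big)<\frac12 .
\end{equation}
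Then, along a subsequence, $c_j$ is of type {\rm(A)} or of type {\rm(M)} for $\Lambda$.
\end{lem}

\begin{proof}
Since $e=\bar\alpha(\bar c)\ge\max[P]=\max Z$, we have $e=\max Z$. Let $d$ be the Jacobi
pseudo-distance of energy $e$ on the plane $\R^3/\Lambda^\perp$. Subsolutions are
$1$-Lipschitz for $d$. The lines on which $Z(l\cdot x)=e$ have length zero. They cut the plane
into strips, finitely many per period. Put
$$
S(\tau)=\int_0^\tau\sqrt{2(e-Z)/(Ql\cdot l)} .
$$
Then $S(l\cdot x)$ is a $C^1$ subsolution. Its increment along a segment of direction $Ql$
equals the length of the segment, provided the segment avoids the {\it bump}
$\{[P]<Z(l\cdot x)\}$.

Let $\Sigma_0=\{l\cdot x=t_0\}$ and $\Sigma_1=\{l\cdot x=t_1\}$ bound the strip with
$t_0<t<t_1$. By (\ref{rho}), the segment of direction $Ql$ through a point with $l\cdot x=t$,
$k\cdot x=\frac12$ crosses this strip without meeting the bump. Call it the {\it free
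segment}. The bump lies in the translates of this strip. So the width of every strip is the
increment of $S$ across it. A subsolution of class $\bar c$ is constant on the boundary lines,
and therefore
$$
\bar c=\sigma S(1)\,l,\qquad |\sigma|\le1 .
$$

{\it Case $|\sigma|<1$.} For $|\sigma'|<1$, the subsolution $W=\sigma'S(l\cdot x)$ is strict
outside the boundary lines, and all subsolutions are constant on each of these lines. So
numbers of both signs are admissible for $l$. By Lemma \ref{flat}, $c_j$ is of type (A).

{\it Case $\sigma=1$.} Let $O\subset M$ be the projection of
$\{l\cdot x=t,\ 0\le k\cdot x\le1\}$, with normal $l$. It is an embedded annulus on which $k$
and $l$ are exact. Its boundary lies in the bump, and it meets the free segment. We claim that
for large $j$ it is a window for every pair of solutions.

Otherwise, take pairs $(u_j,v_j)$ for which it is not, and let $w,w'$ be their limits from
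Lemma \ref{average}. As $G$ is even in $p$, both $U=\bar c\cdot x+w$ and
$U'=-\bar c\cdot x+w'$ are viscosity solutions of $G=e$. They are bounded on the strip. So a
calibrated ray which ends in the strip must come arbitrarily close to its boundary; otherwise
it would have infinite length inside it. Hence in the strip
$U=\min_i\big(U(\Sigma_i)+d(\Sigma_i,\cdot)\big)$, and likewise for $U'$. Since $\sigma=1$,
$U$ increases and $U'$ decreases by the full width across every strip. Up to additive
constants, then,
$$
U=d(\Sigma_0,\cdot)\ge S(l\cdot x)-S(t_0),\qquad
U'=d(\Sigma_1,\cdot)\ge S(t_1)-S(l\cdot x).
$$
Both inequalities are equalities on the free segment. Both are strict in the bump, where the
metric is strictly larger than that of the potential $Z(l\cdot x)$. So at every minimum point
of $w+w'$ on $O$ both are equalities. Such a point is not on $\partial O$, and there
$D^+U=\{S'(t)l\}$ and $D^+U'=\{-S'(t)l\}$.

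By Lemma \ref{sqrt}, the rescaled solutions are uniformly semiconcave. So for large $j$ the
minimum points of $(u_j+v_j)|_O$ avoid $\partial O$, and at these points every
$y\in(c_j+D^+u_j)\cup(c_j-D^+v_j)$ has the form
$z_j+\sqrt{\epsilon_j}\,(S'(t)l+o(1))$. Consequently
$$
l\cdot\partial_yH_j=\sqrt{\epsilon_j}\,\big(S'(t)\,Ql\cdot l+o(1)\big)>0 .
$$
Thus $O$ is a window for $(u_j,v_j)$, a contradiction.

The case $\sigma=-1$ is the same, with normal $-l$ and with $\Sigma_0,\Sigma_1$ exchanged.
\end{proof}

\section{Proof of the main theorem}

Let $\mathcal O\subset\mathfrak F$ be nonempty, open and bounded. We say that a statement
about $H=h+\epsilon P$ holds {\it over} $\mathcal O$ if it holds for all $P\in\mathcal O$ and
all $\epsilon$ below a common positive threshold.

\subsection{Choice of the resonance}\label{choice}
Fix one of the points $y_i$. By Fej\'er approximation, $\mathcal O$ contains a function $P_0$
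which is a trigonometric polynomial in $x$. Let $N_0\geq1$ bound the norms of its modes. Let
$\mathcal L$ contain one vector from each pair $\pm l$ of primitive vectors with $|l|\le N_0$.

Choose a primitive $k\in\Z^3$ which lies in no plane spanned by two vectors of $\mathcal L$,
and such that the circle $\{h=E,\ k\cdot\nabla h=0\}$ meets $B_{\delta/4}(y_i)$. This is
possible because the second condition holds on an open cone of vectors $k$. For
$l\in\mathcal L$, the plane $\Lambda_l=\R k+\R l$ contains no other vector of $\mathcal L$. The
two points $y\in h^{-1}(E)$ with $\nabla h(y)\perp\Lambda_l$ are called {\it strong}, and we
write $\Lambda_y=\Lambda_l$. The average of $P_0(\cdot,y)$ over $\Lambda_y^\perp$ has the form
$Z_y(l\cdot x)$. Adding to $P_0$ a small multiple of $\sum_{l\in\mathcal L}\cos2\pi l\cdot x$,
we make every $Z_y$ nonconstant.

Choose $t$, and then $\rho$, so that (\ref{rho}) holds at all strong points. Choose $\eta>0$
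so small that
$$
P_1=P_0-\eta\,\beta(k\cdot x)\Big(1+\sum_{l\in\mathcal L}\big(\beta(l\cdot x-t)-1\big)\Big)
$$
belongs to $\mathcal O$. The modes of $\beta(k\cdot x)(\beta(l\cdot x-t)-1)$ lie in
$\Lambda_l\setminus\R k$. So for a limit as in Subsection \ref{limit}, with $P=P_1$ and
$k\in\Lambda$, there are only two possibilities:
\begin{itemize}
\item $y_*$ is strong, $\Lambda=\Lambda_{y_*}$, and $[P_1]$ is given by (\ref{model}) with
$Z=Z_{y_*}$;
\item $\Lambda$ contains no vector of $\mathcal L$, and $[P_1]=e_0-\eta\beta(k\cdot x)$.
\end{itemize}

For a strong point $y$, define the {\it depth} of a class $c$ by
$$
D_y(c)=\epsilon^{-1}\,\nabla h(y)\cdot(y-c)-\max Z_y .
$$
Its level sets are the planes parallel to $\Lambda_y$. By (\ref{alpha}) and the convexity of
$h$, classes in $K$ of depth bounded above are $O(\sqrt\epsilon)$-close to $y$. Moreover
$\min_{c+\Lambda_y}h=E+\tau+O(\tau^2)$, where $\tau=\nabla h(y)\cdot(c-y)$. Therefore, in the
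setting of Subsection \ref{limit},
\begin{equation}\label{depth}
\begin{gathered}
\sup_jD_y(c_j)<\infty\iff y_*=y\ \text{ and }\ \Lambda=\Lambda_y,\\
\text{and in that case }\ D_y(c_j)\to e-\max Z_y .
\end{gathered}
\end{equation}

\subsection{Construction of the transition chain}
A {\it $k$-segment} is a nonempty intersection of $K$ with a line parallel to $k$ which misses
$\inte K$. A priori it may be a point. Each depth is constant on it.

\begin{pro}\label{channel}
There are $d_0,s_0>0$ and a nonempty open set $\mathcal O'\subset\mathcal O$ over which the
following hold.
\begin{enumerate}
\item For each strong point $y$, the plane $\{D_y=d_0\}$ meets $\inte K$, and the closed convex
curve $\partial K\cap\{D_y=d_0\}$ is a link.
\item Each $k$-segment on which all depths are at least $d_0$ has length at least
$s_0\sqrt\epsilon$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) For some $d_0>0$, over some neighborhood of $P_1$, every $c\in\partial K$ with
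$D_y(c)\le d_0$ is of type (A) or of type (M) for $\Lambda_y$. Otherwise there is a sequence of
counterexamples with $P_j\to P_1$, $\epsilon_j\to0$ and $\limsup D_y(c_j)\le0$. This
contradicts (\ref{depth}) and Lemma \ref{bottom}.

Over a smaller neighborhood, $\min_KD_y<d_0$. If not, take a sequence of counterexamples with
$c_j$ minimizing $D_y$ on $K_j$. These minima are bounded, by (\ref{alpha}). So (\ref{depth})
gives $e>\max Z_y=\bar\alpha(0)$. By Lemma \ref{average}(2), the plane $c_j+\Lambda_y$ meets
$\inte K_j$, contrary to minimality. Finally, the minimum point of $h$ lies in $\inte K$ and
has large depth. This proves (1). We shrink the neighborhood further, so that it lies in
$\mathcal O$ and $\|P-P_1\|_{C^0}<d_0$ on it.

(2) Consider any sequence in which $c_j$ lies on a $k$-segment of $K_j$. By (\ref{alpha}),
$h\ge h(c_j)-C\epsilon_j$ on $c_j+\R k$. Hence $k\cdot\nabla h(c_j)=O(\sqrt{\epsilon_j})$, that
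is, $k\in\Lambda$. By Lemma \ref{average}(2), $\bar\alpha\ge e$ on $\bar c+\R k$. If the
lengths of the segments are $o(\sqrt{\epsilon_j})$, Lemma \ref{flat} shows that no number is
admissible for $k$.

It follows that for some $d_1$, over a neighborhood of $P_1$, the $k$-segments on which all
depths are at least $d_1$ have length at least $\sqrt\epsilon/d_1$. Indeed, counterexamples
with $d_1\to\infty$ and $P_j\to P_1$ would have $[P_1]=e_0-\eta\beta(k\cdot x)$, by
(\ref{depth}). This contradicts Lemma \ref{weak}.

It remains to treat the segments with $d_0\le D_y\le d_1$ for some strong $y$. We take the
strong points one at a time, shrinking the open set each time. By Theorem \ref{generic} on the
slow torus of $\Lambda_y$, adding a small slow potential gives a function $P_2$ in the current
open set whose homogenized Hamiltonian at $y$ is regular. Over a neighborhood of $P_2$, the
lengths of the segments in question are bounded below by a positive multiple of
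$\sqrt\epsilon$. Indeed, for counterexamples with $P_j\to P_2$, (\ref{depth}) gives
$\Lambda=\Lambda_y$ and $e\ge\max Z_y+d_0>\max[P_2]$. This contradicts Lemma \ref{strong}.
\end{proof}

\begin{pro}\label{chain}
Every nonempty open subset of $\mathfrak F$ contains a nonempty open set over which there is a
transition chain meeting all the balls $B_{\delta/2}(y_i)$.
\end{pro}

\begin{proof}
We first treat one ball. Work over the set $\mathcal O'$ of Proposition \ref{channel}, and let
$\pi$ be the projection along $k$. The $k$-segments are the fibers $I_b=K\cap\pi^{-1}(b)$ over
the closed convex curve $\partial(\pi K)$. Each inequality $D_y<d_0$ cuts an open arc from this
curve. The closures of these arcs are disjoint, because $K\cap\{D_y\le d_0\}$ shrinks to $y$ as
$\epsilon\to0$. For each of the remaining closed arcs, call the union of the relative interiors
of its fibers a {\it channel}. All points of a channel are of type (A).

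A channel is connected. Indeed, if it were split into two relatively closed sets, each would be
a union of fibers. The lengths of the fibers are bounded below, so as $b'\to b$ the midpoints
of $I_{b'}$ accumulate only in the relative interior of $I_b$. The arc would therefore be split
into two closed sets as well. Thus each channel is a link, with $\Pi=\R^3$. Its two end fibers
lie in the curves of Proposition \ref{channel}(1). Hence the channels and these curves form a
transition chain.

Choose a point $y\in B_{\delta/4}(y_i)$ which is not strong and satisfies $h(y)=E$,
$k\cdot\nabla h(y)=0$. The maximum points of $c\mapsto\nabla h(y)\cdot c$ on $K$ form a union
of $k$-segments, and they tend to $y$ as $\epsilon\to0$. Their depths tend to infinity. So the
chain meets $B_{\delta/2}(y_i)$.

Now repeat the construction for $i=0,\dots,N$, each time inside the open set just obtained. Let
$k',\mathcal L'$ be the data of the preceding step. In Subsection \ref{choice}, take $N_0$ so
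large that $\mathcal L$ contains $k'$ and $\mathcal L'$ up to signs. Let $y$ be a new strong
point with $\Lambda_y=\R k+\R k'$. It was not strong at the preceding step, since $k$ lies in no
plane spanned by $k'$ and a vector of $\mathcal L'$. In the plane $\{D_y=d_0\}$, take a line
parallel to $k'$ which supports the intersection of $K$ with this plane. It misses $\inte K$, so
it cuts out a $k'$-segment near $y$. All depths of the preceding step are large on this segment.
Its relative interior therefore lies both in a channel of the preceding chain and in a curve of
the new one. So the union of the $N+1$ chains is a transition chain.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal W$ be the union of the open sets
$\{\epsilon P:P\in\mathcal O',\ 0<\epsilon<\epsilon'\}$ given by Proposition \ref{chain}. We
take each threshold $\epsilon'$ so small that the Lipschitz constant in Lemma \ref{sqrt} is less
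than $\delta/2$. Let $\mathcal D\subset\mathcal W$ be the set of perturbations for which the
conclusion of the theorem holds.

{\it If $\epsilon P\in\mathcal W$ and $H$ is regular, then $\epsilon P\in\mathcal D$.} Choose
$c_i\in B_{\delta/2}(y_i)$ on the transition chain. We work in the energy level $E$ of
$M\times\R^3$, and lift $x_0,x_N$ to $M$. Let $Y_0$ be the forward orbit of the part of
$B_\delta(x_0,y_0)$ in this level. For $1\le q\le p$, let $Y_q$ be the forward orbit of
$Y_{q-1}\cap\{y\in B_\delta(y_{i_q})\}$. Let $X_q$ be the closure of $Y_q$.

By Lemmas \ref{sqrt} and \ref{orbit}(1), the solution $h^\infty_{c_0}(x_0,\cdot)$ is carried by
$X_0$. By Theorem \ref{connect}, the chain lies in $R(X_0)$. Suppose that it lies in
$R(X_{q-1})$. Then $X_{q-1}$ carries a backward solution for $c_{i_q}$. Its graph lies in the
open set $\{y\in B_\delta(y_{i_q})\}$, hence in $X_q$. By Theorem \ref{connect} again, the chain
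lies in $R(X_q)$. In the end $c_N\in R(X_p)$, so $X_p$ meets the open ball
$B_\delta(x_N,y_N)$. Then so does $Y_p$, which gives the required orbit.

By Theorem \ref{generic}, $\mathcal D$ is therefore dense in $\mathcal W$. For each sequence of
indices, the existence of the orbit is an open condition, because the balls are open and $E$ is
a regular value of $H$. Hence $\mathcal W\setminus\mathcal D$ is meager.

By Proposition \ref{chain}, for every $P$ in an open dense subset of $\mathfrak S_a$ there is
$a_P\in(0,a]$ such that $\lambda P\in\mathcal W$ for $0<\lambda\le a_P$. The Kuratowski--Ulam
theorem \cite{Ox} states that a meager subset of $\mathfrak S_a\times(0,\infty)$ has meager
fibers over a residual subset of $\mathfrak S_a$. Apply it to
$\{(P,\lambda):\lambda P\in\mathcal W\setminus\mathcal D\}$. We obtain a residual set
$\mathfrak R_a\subset\mathfrak S_a$ such that
$R_P=\{\lambda\in(0,a_P]:\lambda P\in\mathcal D\}$ is residual in $[0,a_P]$ for each
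$P\in\mathfrak R_a$. These sets define $\mathfrak C_a$. \qed

\begin{thebibliography}{MVV}
\bibitem[Ar1]{Ar1} V. I. Arnold, {\it Instability of dynamical systems with several degrees of
freedom}, Soviet Math. Dokl. {\bf 5} (1964), 581--585.
\bibitem[Ar2]{Ar2} V. I. Arnold, {\it The stability problem and ergodic properties for
classical dynamical systems}, Proc. Int. Congress Math., Moscow, 1966.
\bibitem[Ba1]{Ba1} V. Bangert, {\it Mather sets for twist maps and geodesics on tori}, Dynamics
Reported {\bf 1} (1988), 1--56.
\bibitem[Ba2]{Ba2} V. Bangert, {\it Geodesic rays, Busemann functions and monotone twist maps},
Calc. Var. Partial Differential Equations {\bf 2} (1994), 49--63.
\bibitem[Be]{Be} P. Bernard, {\it The dynamics of pseudographs in convex Hamiltonian systems},
J. Amer. Math. Soc. {\bf 21} (2008), 615--669.
\bibitem[BC]{BC} P. Bernard and G. Contreras, {\it A generic property of families of Lagrangian
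systems}, Ann. of Math. {\bf 167} (2008), 1099--1108.
\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin and K. Zhang, {\it Arnold diffusion in arbitrary
degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. {\bf 217} (2016),
1--79.
\bibitem[BK]{BK} D. Bernstein and A. Katok, {\it Birkhoff periodic orbits for small
perturbations of completely integrable Hamiltonian systems with convex Hamiltonians}, Invent.
Math. {\bf 88} (1987), 225--241.
\bibitem[CS]{CS} P. Cannarsa and C. Sinestrari, {\it Semiconcave functions, Hamilton--Jacobi
equations, and optimal control}, Birkh\"auser, 2004.
\bibitem[C1]{C1} C.-Q. Cheng, {\it Arnold diffusion in nearly integrable Hamiltonian systems},
arXiv:1207.4016.
\bibitem[C2]{C2} C.-Q. Cheng, {\it Dynamics around the double resonance}, Camb. J. Math.
{\bf 5} (2017), 153--228.
\bibitem[C3]{C3} C.-Q. Cheng, {\it The genericity of Arnold diffusion in nearly integrable
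Hamiltonian systems}, arXiv:1801.02921.
\bibitem[CX]{CX} C.-Q. Cheng and J. Xue, {\it Arnold diffusion in nearly integrable Hamiltonian
systems of arbitrary degrees of freedom}, arXiv:1503.04153.
\bibitem[CY1]{CY1} C.-Q. Cheng and J. Yan, {\it Existence of diffusion orbits in a priori
unstable Hamiltonian systems}, J. Differential Geom. {\bf 67} (2004), 457--517.
\bibitem[CY2]{CY2} C.-Q. Cheng and J. Yan, {\it Arnold diffusion in Hamiltonian systems: a
priori unstable case}, J. Differential Geom. {\bf 82} (2009), 229--277.
\bibitem[CI]{CI} G. Contreras and R. Iturriaga, {\it Global minimizers of autonomous
Lagrangians}, IMPA, 1999.
\bibitem[CP]{CP} G. Contreras and G. Paternain, {\it Connecting orbits between static classes
for generic Lagrangian systems}, Topology {\bf 41} (2002), 645--666.
\bibitem[DLS]{DLS} A. Delshams, R. de la Llave and T. M. Seara, {\it A geometric mechanism for
diffusion in Hamiltonian systems overcoming the large gap problem}, Mem. Amer. Math. Soc.
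{\bf 179} (2006), no. 844.
\bibitem[Ev]{Ev} L. C. Evans, {\it The perturbed test function method for viscosity solutions
of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 111} (1989), 359--375.
\bibitem[Fa]{Fa} A. Fathi, {\it Weak KAM theorem in Lagrangian dynamics}, lecture notes, 2008.
\bibitem[FS]{FS} A. Fathi and A. Siconolfi, {\it Existence of $C^1$ critical subsolutions of
the Hamilton--Jacobi equation}, Invent. Math. {\bf 155} (2004), 363--388.
\bibitem[Gu]{Gu} A. Gulkanov, {\it The Arnold diffusion conjecture for generic analytic
Hamiltonian systems with three or more degrees of freedom}, arXiv:2612.36634.
\bibitem[He]{He} G. A. Hedlund, {\it Geodesics on a two-dimensional Riemannian manifold with
periodic coefficients}, Ann. of Math. {\bf 33} (1932), 719--739.
\bibitem[KZ1]{KZ1} V. Kaloshin and K. Zhang, {\it Arnold diffusion for smooth systems of two
and a half degrees of freedom}, Ann. of Math. Studies 208, Princeton, 2020.
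\bibitem[KZ2]{KZ2} V. Kaloshin and K. Zhang, {\it Dynamics of the dominant Hamiltonian, with
applications to Arnold diffusion}, arXiv:1410.1844.
\bibitem[LC]{LC} X. Li and C.-Q. Cheng, {\it Connecting orbits of autonomous Lagrangian
systems}, Nonlinearity {\bf 23} (2010), 119--141.
\bibitem[Mar]{Mar} J.-P. Marco, {\it A symplectic approach to Arnold diffusion problems}, in
Hamiltonian Systems, MSRI Publ. 72, Cambridge, 2024.
\bibitem[Ma1]{Ma1} J. N. Mather, {\it Differentiability of the minimal average action as a
function of the rotation number}, Bol. Soc. Brasil. Mat. {\bf 21} (1990), 59--70.
\bibitem[Ma2]{Ma2} J. N. Mather, {\it Variational construction of connecting orbits}, Ann.
Inst. Fourier {\bf 43} (1993), 1349--1386.
\bibitem[Ma3]{Ma3} J. N. Mather, {\it Arnold diffusion I: announcement of results}, J. Math.
Sci. {\bf 124} (2004), 5275--5289.
\bibitem[MVV]{MVV} K. Mulmuley, U. V. Vazirani and V. V. Vazirani, {\it Matching is as easy as
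matrix inversion}, Combinatorica {\bf 7} (1987), 105--113.
\bibitem[Ox]{Ox} J. C. Oxtoby, {\it Measure and category}, 2nd ed., Springer, 1980.
\bibitem[Tr]{Tr} D. Treschev, {\it Evolution of slow variables in a priori unstable Hamiltonian
systems}, Nonlinearity {\bf 17} (2004), 1803--1841.
\end{thebibliography}
\end{document}
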